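\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tr}{\operatorname{tr}}
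\newcommand{\id}{\operatorname{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathfrak{h}}

\begin{document}

\title{Derived equivalences and the motives of fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In this paper, we compare the motives of smooth projective varieties
whose derived categories are equivalent. We prove that, in
characteristic zero and in dimension at most four, such varieties have
isomorphic homological motives. This settles the homological form of a
conjecture of Orlov~\cite{orlov1} in these dimensions. For a pair of
rationally connected complex fourfolds, we prove the conjecture in its
original form, which concerns Chow motives.

By a variety over a field $k$, we mean a smooth, projective, and
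geometrically connected $k$-scheme. Two varieties $X$ and $Y$ are
derived equivalent if there is a $k$-linear exact equivalence
$D^b(X) \simeq D^b(Y)$. They then have the same dimension $n$, and the
equivalence is given by a perfect complex $\mathcal{P}$ on
$X \times Y$; see~\cite{orlov,huybrechts}. The class
$v(\mathcal{P}) = \ch(\mathcal{P})\sqrt{\td(X \times Y)}$ induces an
isomorphism
$$\Phi \colon H^*(X) \longrightarrow H^*(Y),$$
and both $\Phi$ and its inverse are given by algebraic cycles. However,
$\Phi$ does not respect the grading. Orlov conjectured that the Chow
motives of $X$ and $Y$ with rational coefficients are nevertheless
isomorphic~\cite[Conjecture~1]{orlov1}.

The conjecture holds if the support of $\mathcal{P}$ has dimension
$n$~\cite{orlov1}, and it holds for complex
surfaces~\cite{huybrechts1,fuvial}. Its homological form was proved by
Maulik--Shen--Yin~\cite{msy} for hyper-K\"{a}hler varieties of
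$K3^{[m]}$-type and by Abuaf~\cite{abuaf2} for direct factors of
holomorphic symplectic varieties. For general varieties of dimension
greater than two, the earlier results concern realizations. The Hodge
numbers of threefolds are derived invariants by
Popa--Schnell~\cite{popaschnell}, and
Achter--Casalaina-Martin--Vial~\cite{acv} compare their cohomology
groups together with the coniveau filtration. The Hodge numbers of
fourfolds are derived invariants by~\cite{abuaf} and the observation,
reported by Antieau~\cite{antieau}, that the signature is a derived
invariant. Abuaf~\cite{abuaf1} refined this observation and obtained
the same conclusion for fivefolds with trivial canonical bundle. Our
main result provides the algebraic cycles. We write $h(X)$ for the
motive of $X$ with rational coefficients modulo homological
equivalence.

\begin{bigthm}\label{main}Let $k$ be a field of characteristic zero. If
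$X$ and $Y$ are derived equivalent varieties over $k$ of dimension
$n \leqslant 4$, then
$$h(X) \simeq h(Y).$$
That is, there are cycles of codimension $n$ on $X \times Y$ and
$Y \times X$, with rational coefficients and defined over $k$, that
induce mutually inverse isomorphisms between $H^i(X)$ and $H^i(Y)$ for
all $i$.
\end{bigthm}

No case of the Hodge conjecture or the standard conjectures is assumed.
We note that the candidate isomorphism proposed
in~\cite[Conjecture~2]{orlov1}, namely, the codimension $n$ component
of $v(\mathcal{P})$ after a twist by line bundles, was shown by
Ma--Tu--Yang~\cite{mty} to fail in every dimension $n \geqslant 3$. In
dimension five, we need a hypothesis, but only on one of the two
varieties.

\begin{bigthm}\label{five}Let $X$ and $Y$ be derived equivalent complex
fivefolds. If the standard conjecture of Lefschetz type holds for $X$
in degrees two and three, then $h(X) \simeq h(Y)$. This is the case if
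$\CH_0(X)$ is supported on a surface and, in particular, if $X$ is
rationally connected.
\end{bigthm}

\begin{bigthm}\label{chow}Two derived equivalent complex varieties $X$
and $Y$ have isomorphic Chow motives with rational coefficients in each
of the following cases.
\begin{enumerate}
\item[(1)]They are fourfolds, and both $\CH_0(X)$ and $\CH_0(Y)$ are
supported on curves.
\item[(2)]They satisfy the hypotheses of Theorem~\ref{main} or
Theorem~\ref{five}, and the Chow motive of $X$ is finite dimensional in
the sense of Kimura~\cite{kimura}.
\end{enumerate}
\end{bigthm}

We sketch the proof of Theorem~\ref{main} for $n = 4$. The category of
homological motives is not known to be semisimple, and the K\"{u}nneth
projectors of a fourfold are not known to be algebraic. The
Krull--Schmidt theorem does hold, however, so it suffices to show that
the difference
$$\delta(N) = m_N(h(X)) - m_N(h(Y))$$
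of the multiplicities of an indecomposable motive $N$ is always zero.
The existence of $\Phi$ and Poincar\'{e} duality give the relations
$$\textstyle{ \sum_{j \in \Z} \delta(N(j)) = 0, \hskip10mm
\delta(N) = \delta(N^{\vee}(-4)). }$$
We first prove that $\delta(N) = 0$ whenever $N$ has cohomology in some
degree $\leqslant 2$. Here we use the theorem of Popa--Schnell in
degree one, a theorem of Abuaf~\cite{abuaf2} for the transcendental
part of degree two, and a version of the signature argument for spaces
of algebraic correspondences for the remaining part. The relations then
show that, if $\delta$ is not identically zero, there is a motive $N$
with cohomology in degree three only such that
$\delta(N^{\vee}(-3)) = -\delta(N) \neq 0$. But the Hodge--Riemann
relations force such an $N$ to be isomorphic to $N^{\vee}(-3)$, which
is a contradiction.

For fivefolds, the signature argument moves from degree two to degree
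three and no longer controls the Picard number. To recover it, we
reduce modulo $p$ and compare the Hodge and conjugate filtrations in
the cyclic homology of the total space of a power of the canonical
bundle.

We end by pointing out what is not proved. The argument uses in an
essential way that endomorphism algebras of homological motives are
finite dimensional. It therefore does not give Orlov's conjecture for
the Chow motives of arbitrary threefolds or fourfolds. We also do not
know how to remove the hypothesis in Theorem~\ref{five}.

\section{Homological motives}\label{motivesection}

In this section, we fix our conventions and prove three lemmas, the
last two of which compare multiplicities. We refer to~\cite{scholl}
for the construction of the category of motives.

Let $k$ be a subfield of $\C$. By a motive, we mean a homological
motive over $k$ with rational coefficients. The functor $h$ is
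contravariant, and $h(X)^{\vee} = h(X)(n)$ if $X$ has dimension $n$. We
write $H^*(M)$ for the Betti realization and identify $H^i(M(j))$ with
$H^{i+2j}(M)$. The realization is faithful, so we may view a morphism
$M \to M'(j)$ as a linear map $H^*(M) \to H^*(M')$ that raises degrees
by $2j$. We call it an \emph{algebraic map of degree $j$}. An
\emph{algebraic map} is a finite sum of such maps of varying degrees,
and we reserve the word \emph{morphism} for degree zero. A motive has
\emph{weight} $w$ if its cohomology is concentrated in degree $w$.

Idempotents split, and the $\Q$-algebras $\End(M)$ are finite
dimensional. Hence, every motive is a finite sum of indecomposable
motives, and these have local endomorphism algebras. In any additive
category, a decomposition into objects with local endomorphism rings is
unique up to isomorphism and order~\cite[Theorem~4.2]{krause}. We write
$m_N(M)$ for the multiplicity of the indecomposable motive $N$ in $M$.

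\begin{lemma}\label{cayley}If the morphisms $f \colon M \to M'$ and
$g \colon M' \to M$ are both bijective on cohomology, then both are
isomorphisms.
\end{lemma}

\begin{proof}By the Cayley--Hamilton theorem, the inverses of the
linear maps $gf$ and $fg$ are polynomials in $gf$ and $fg$,
respectively.
\end{proof}

\begin{lemma}\label{fitting}Let $F$ be an additive functor from motives
to vector spaces, and let $f \colon M \to M'$ and $g \colon M' \to M$
be morphisms such that $F(gf)$ is bijective. If $N$ is indecomposable
and $F(N) \neq 0$, then $m_N(M) \leqslant m_N(M')$.
\end{lemma}

\begin{proof}The projectors in the Fitting decomposition of $gf$ are
polynomials in $gf$. So $M = M_0 \oplus M_1$ with $gf$ nilpotent on
$M_0$ and invertible on $M_1$. Since $F(M_0) = 0$, we have
$m_N(M) = m_N(M_1)$, and $M_1$ is a retract of $M'$.
\end{proof}

The next lemma is a form of a result of Gordon--Green~\cite{gordongreen}
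on graded modules.

\begin{lemma}\label{orbit}Suppose that there is an algebraic map from
$M$ to $M'$ with an algebraic inverse. For every indecomposable motive
$N$,
$$\textstyle{ \sum_{j \in \Z} m_{N(j)}(M) =
\sum_{j \in \Z} m_{N(j)}(M'). }$$
\end{lemma}

\begin{proof}We work in the additive category of motives and algebraic
maps. The endomorphism algebra $E = \bigoplus_j E_j$ of $N$ in this
category is graded, and $E_0$ is local. Let $I$ be the sum of the
radical of $E_0$ and the $E_j$ with $j \neq 0$. An element of $E_j$
with $j \neq 0$ is nilpotent, so its products with elements of $E_{-j}$
are not invertible. Hence, $I$ is a two-sided ideal. It is spanned by
nilpotent elements, so all positive powers of an element of $I$ have
trace zero on $H^*(N)$. It follows that $I$ is a nil ideal and that $E$
is local.

Next, let $N'$ be indecomposable, and let $f = \sum f_j$ and
$g = \sum g_j$ be mutually inverse algebraic maps between $N$ and $N'$.
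Since $\sum_j g_{-j}f_j = \id$ and $E_0$ is local, some $g_{-j}f_j$ is
invertible, and then $f_j \colon N \to N'(j)$ is an isomorphism. So $N$
and $N'$ are isomorphic in the present category if and only if they are
Tate twists of one another. The lemma now follows from the uniqueness
of decompositions.
\end{proof}

\section{The Mukai pairing}\label{mukaisection}

We collect the known results on derived equivalences that we need and
draw their first consequences for multiplicities.

Let $X$ be a variety of dimension $n$ over $k \subset \C$. We write $L$
for the cup product with the class of an ample divisor defined over
$k$, and $P^i \subset H^i(X)$ for the primitive part. Let $C$ be the
Weil operator, which acts on $H^{p,q}$ by $(\sqrt{-1})^{p-q}$. It is
real and commutes with every algebraic map. We define two bilinear
forms on $H^*(X) \otimes \R$ by setting, for $v$ of degree $i$,
$$Q(v,w) = (-1)^{i(i-1)/2}\int_X v \cup w, \hskip10mm
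S(v,w) = Q(Cv,w).$$
The form $Q$ is $(-1)^n$-symmetric, the form $S$ is symmetric on the
sum of the groups of degree $i \equiv n \bmod 2$, and $L$ is
skew-adjoint for both. The Hodge--Riemann relations state that
\begin{equation}\label{hodgeriemann}
S(v,L^{n-i}v) > 0 \hskip6mm \text{for all $0 \neq v \in P^i \otimes \R$.}
\end{equation}

In the remainder of this section, $X$ and $Y$ are derived equivalent
varieties of dimension $n$, and $\mathcal{P}$, $\Phi$, and $\delta$ are
as in the Introduction. By~\cite[Corollary~5.21]{huybrechts},
\begin{equation}\label{serre}
\mathcal{P} \otimes p_X^*\omega_X \simeq
\mathcal{P} \otimes p_Y^*\omega_Y.
\end{equation}

\begin{lemma}\label{isometry}The map $\Phi$ and its inverse are
algebraic, and $\Phi$ preserves the forms $Q$ and $S$.
\end{lemma}

\begin{proof}The inverse is induced by the Mukai vector of the kernel
of the inverse equivalence. Let $v^{\vee} = (\sqrt{-1})^iv$ for $v$ of
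degree $i$. By C\u{a}ld\u{a}raru~\cite{caldararu}, see
also~\cite[Proposition~5.44]{huybrechts}, the map $\Phi$ preserves the
pairing $\int e^{c_1/2} \cup v^{\vee} \cup w$. By~\eqref{serre}, it
commutes with multiplication by $e^{-c_1}$, and hence, with
multiplication by $e^{-c_1/2}$, which is a universal polynomial in
$e^{-c_1}$. So $\Phi$ preserves $\int v^{\vee} \cup w$. This form is
equal to $Q$ in even degrees and to $\sqrt{-1}\,Q$ in odd degrees.
Finally, $\Phi$ preserves the parity of the degree and commutes
with~$C$.
\end{proof}

Lemma~\ref{orbit} and Poincar\'{e} duality now show that, for every
indecomposable $N$,
\begin{equation}\label{relations}
\textstyle{ \sum_{j \in \Z} \delta(N(j)) = 0, \hskip10mm
\delta(N) = \delta(N^{\vee}(-n)). }
\end{equation}
The following result is due to
Abuaf~\cite[Theorem~1 and Proposition~2.1]{abuaf2}. For fourfolds, the
underlying isomorphism goes back to~\cite{abuaf}.

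\begin{theorem}\label{abuaftheorem}Let $\eta$ be the class of an ample
line bundle on $X$. For every $z \in \C$, the map
$$\Theta_z(\beta) = e^{-z\eta} \cup
\Phi^{-1}(\beta \cup \Phi(e^{z\eta}))$$
takes $H^{0,2}(Y)$ to $H^{0,2}(X)$, and for $z = \sqrt{-1}$ it is a
bijection between these spaces.
\end{theorem}

\begin{proposition}\label{lowdegree}If $N$ is an indecomposable motive
such that one of $H^0(N)$, $H^1(N)$, and $H^{0,2}(N)$ is nonzero, then
$\delta(N) = 0$.
\end{proposition}

\begin{proof}By Lemma~\ref{fitting} and symmetry, it suffices to find,
for each of the three functors, a morphism $h(Y) \to h(X)$ that it
takes to a bijection. For $H^0$, we use the product of a closed point
of $Y$ with $X$.

For $H^1$, we use that $J_X = \Pic^0(X)$ and $J_Y = \Pic^0(Y)$ are
isogenous over $k$. This is the theorem of
Popa--Schnell~\cite{popaschnell}, as extended to arbitrary fields
in~\cite[Theorem~A.1]{honigs}. Let $g$ be their dimension, which we may
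assume to be positive. We have bijections
$$H^1(Y) \to H^{2n-1}(Y) \to H^1(J_Y) \to H^1(J_X) \to
H^{2g-1}(J_X) \to H^1(X).$$
The first and fourth are Lefschetz isomorphisms, the third is induced
by an isogeny, and the other two are induced by Poincar\'{e} divisors,
which exist over $k$ with rational coefficients. All of them are
algebraic, and the composite has degree zero.

Finally, $\Theta_z$ is a polynomial in $z$, so
Theorem~\ref{abuaftheorem} shows that it maps $H^{0,2}(Y)$ bijectively
to $H^{0,2}(X)$ for some integer $z$. For this $z$, and for $\eta$
defined over $k$, the formula for $\Theta_z$ defines an algebraic map.
Its component of degree zero is the required morphism.
\end{proof}

\section{Polarized motives}\label{polarizedsection}

In this section, we apply the Hodge--Riemann relations to spaces of
algebraic correspondences. The method is that of
Lieberman~\cite{lieberman} and Kleiman~\cite{kleiman}, and
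Lemmas~\ref{blocks} and~\ref{zerocycles} are standard. We include their
proofs, since we assume the standard conjecture only in a range of
degrees.

If $N$ has weight $w$, then so does $N^* = N^{\vee}(-w)$, and a
morphism $N \to N^*$ defines a bilinear form $q$ on $H^w(N)$.

\begin{definition}A morphism $N \to N^*$ is \emph{positive} if the form
$q(Cv,v')$ on $H^w(N) \otimes \R$ is symmetric and positive definite.
The motive $N$ is \emph{polarized} if there exists a positive morphism
$N \to N^*$ that is an isomorphism of motives.
\end{definition}

A positive morphism is bijective on cohomology and restricts to a
positive morphism on every summand. If $N$ is polarized, then so is
$N^*$, so Lemma~\ref{cayley} shows that every summand of $N$ is
polarized. For example, the motive of a finite extension of $k$ is
polarized by the trace form, and hence, every Artin motive is
polarized.

For $0 \leqslant i \leqslant n$, we write $B_i(X)$ for the statement
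that some algebraic map of degree $i-n$ restricts to a bijection
$H^{2n-i}(X) \to H^i(X)$. This is the standard conjecture of Lefschetz
type in degree $i$. The statements $B_0(X)$ and $B_n(X)$ are trivially
true, and the proof of Proposition~\ref{lowdegree} with $Y = X$ proves
$B_1(X)$.

\begin{lemma}\label{blocks}If $B_i(X)$ holds for all $i \leqslant d$,
then the projectors onto the summands $L^rP^i$ with $i \leqslant d$ in
the Lefschetz decomposition of $H^*(X)$ are morphisms, and their images
are polarized motives.
\end{lemma}

\begin{proof}By the Cayley--Hamilton theorem, there is an algebraic map
$\theta_i$ of degree $i-n$ that is inverse to $L^{n-i}$ on
$H^{2n-i}(X)$. Suppose inductively that the K\"{u}nneth projectors
$\pi_j$ and $\pi_{2n-j}$ are algebraic for $j < i$. Replacing
$\theta_i$ by
$$\textstyle{ (\id - \sum_{j<i}\pi_j) \circ \theta_i \circ
(\id - \sum_{j<i}\pi_{2n-j}), }$$
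we arrange that it vanishes outside $H^{2n-i}(X)$. Then
$\pi_i = \theta_iL^{n-i}$ and $\pi_{2n-i} = L^{n-i}\theta_i$ are
algebraic. The projector onto $P^i$ is
$e_i = \pi_i - L\theta_{i-2}L^{n-i+1}\pi_i$, where $\theta_j = 0$ for
$j < 0$, and the projector onto $L^rP^i$ is
$L^re_i\theta_iL^{n-i-r}$.

Poincar\'{e} duality identifies the dual of $P^i$ with a twist of
$L^{n-i}P^i$. The form $Q(v,L^{n-i}v')$ is positive
by~\eqref{hodgeriemann}, and $\theta_i$ provides the inverse of the
corresponding morphism. So $P^i$ is polarized, and $L^rP^i$ is
isomorphic to $P^i(-r)$.
\end{proof}

\begin{lemma}\label{zerocycles}If $X$ is a complex variety such that
$\CH_0(X)$ is supported on a surface, then $B_i(X)$ holds for
$i \leqslant 3$.
\end{lemma}

\begin{proof}The decomposition of the diagonal of
Bloch--Srinivas~\cite{blochsrinivas} gives a smooth projective surface
$T$, a smooth projective scheme $D$, and a morphism
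$$h(T) \oplus h(D)(-1) \longrightarrow h(X)$$
that is surjective on cohomology. For $i \leqslant 3$,
Lemma~\ref{blocks} shows that the degree $i$ part of the source is a
polarized motive $N$. Let $u \colon N \to h(X)$ be the restriction. The
transpose of $u$ embeds $H^{2n-i}(X)$ as a sub-Hodge structure of
$H^i(N^*)$, and the form defined by a polarization $N^* \to N$ is
non-degenerate on it. So the composite of the transpose, the
polarization, and $u$ is a bijection $H^{2n-i}(X) \to H^i(X)$.
\end{proof}

The next result is a motivic version of the signature calculation
in~\cite{antieau,abuaf1}. Its hypothesis concerns $X$ only.

\begin{proposition}\label{signature}Let $X$ and $Y$ be derived
equivalent varieties of dimension $n$, and let $N$ be an indecomposable
polarized motive whose weight has the parity of $n$. For
$i \equiv n \bmod 2$, let $N_i$ be the Tate twist of $N$ of weight $i$,
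and let $A^i(Z) = \Hom(N_i,h(Z))$. If
$$L^{n-i} \colon A^i(X) \longrightarrow A^{2n-i}(X)$$
is bijective for all such $i \leqslant n$, then
$\delta(N_i) = \delta(N_{2n-i})$ for all $i$, and
$$\textstyle{ \sum_{i \,\equiv\, n+2 \bmod 4} \delta(N_i) = 0. }$$
\end{proposition}

\begin{proof}Let $q$ be the form defined by a polarization of $N$, and
let $(e_a)$ be a basis of $H^*(N) \otimes \R$ that is orthonormal for
$q(Cv,v')$. For $Z = X$ and $Z = Y$, we consider the space
$A(Z) = \bigoplus_i A^i(Z)$ of algebraic maps from $N$ to $h(Z)$ and
the symmetric form
$$\textstyle{ \langle f,f' \rangle = \sum_a S(f(e_a),f'(e_a)) }$$
on $A(Z) \otimes \R$. It pairs degree $i$ with degree $2n-i$, and $L$
is skew-adjoint.

We say that $Z$ is good if $L^{n-i} \colon A^i(Z) \to A^{2n-i}(Z)$ is
bijective for all $i \leqslant n$. In this case, $A(Z)$ has a Lefschetz
decomposition. If $f \neq 0$ is primitive of degree $n-2s$, then its
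values are primitive classes, so $\langle f,L^{2s}f \rangle > 0$
by~\eqref{hodgeriemann}. Hence, $A(Z) \otimes \R$ is an orthogonal sum
of subspaces with bases $f,Lf,\dots,L^{2s}f$. Each of these is the sum
of $s$ hyperbolic planes and a line of sign $(-1)^s$. Its negative
index is therefore the number of odd integers between $-s$ and $s$. We
conclude that the form is non-degenerate with negative index
$$\textstyle{ \sum_{i \,\equiv\, n+2 \bmod 4} \dim A^i(Z). }$$

By hypothesis, $X$ is good, and by Lemma~\ref{isometry}, composition
with $\Phi$ is an isometry from $A(X)$ onto $A(Y)$. So the form on
$A(Y) \otimes \R$ is non-degenerate, which implies that $A^i(Y)$ and
$A^{2n-i}(Y)$ have the same dimension. Since $L^{n-i}$ is injective on
$H^i(Y)$, it follows that $Y$ is good, too. In particular, the
displayed sum is the same for $X$ and $Y$.

It remains to prove that
$\dim A^i(Z) = m_{N_i}(h(Z)) \cdot \dim \End(N)$. Given
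$0 \neq f \in A^i(Z)$, we choose $f' \in A^{2n-i}(Z)$ with
$\langle f,f' \rangle \neq 0$. The transpose of $f'$ followed by the
inverse of the polarization is, up to a sign, a morphism
$r \colon h(Z) \to N_i$ such that $q(rf(v),v') = Q(f(v),f'(v'))$. Hence,
$$\textstyle{ \tr(rf) = \sum_a q(Crf(e_a),e_a) =
\langle f,f' \rangle \neq 0. }$$
So $rf$ is not nilpotent, and since $\End(N)$ is local, it is
invertible. This shows that every nonzero morphism $N_i \to h(Z)$ is
split injective. If we write $h(Z) = N_i^{\oplus m} \oplus M$ with
$m_{N_i}(M) = 0$, then it follows that $\Hom(N_i,M) = 0$, as desired.
\end{proof}

\section{Cyclic homology and Chern numbers}\label{cyclicsection}

In this section, which is used only for Theorem~\ref{five}, we show
that derived equivalent complex fivefolds have the same second Betti
number.

Let $\kappa$ be an algebraically closed field of characteristic $p$, and
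let $X$ be a variety over $\kappa$ of dimension $n < p-1$ that lifts to
$W_2(\kappa)$. Given a line bundle $\mathcal{L}$ on $X$, we put
$\mathcal{M} = \mathcal{L}^{p}$ and consider
$$\textstyle{ \pi \colon V = \Spec_X(\bigoplus_{m \geqslant 0}
\mathcal{M}^{m}) \longrightarrow X. }$$
The action of $\kappa^*$ on the fibers decomposes the cyclic homology of
$V$ over $\kappa$ into eigenspaces $\HC_*(V)_m$, and we define
$$\textstyle{ F_m(z) = \sum_{r \in \Z} \dim \HC_r(V)_m \cdot z^r. }$$

\begin{lemma}\label{conjugate}The series
$$\frac{F_p(z)}{1+z} - \frac{F_1(z)}{1-z^2} \in \Z((z))$$
is a Laurent polynomial, and its value at $z = -1$ is
$p(p-1)\,c_{n-1}(X)\,c_1(\mathcal{L})$.
\end{lemma}

\begin{proof}Since $\dim V < p$, we may define a map of mixed complexes
from the Hochschild complex to $(\Omega_V^*,0,d)$ that takes
$a_0 \otimes \dots \otimes a_r$ to $a_0\,da_1 \cdots da_r/r!$ for
$r \leqslant \dim V$ and to zero otherwise. It is a quasi-isomorphism
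by the Hochschild--Kostant--Rosenberg theorem;
see~\cite[Sections~2.3 and~3.4]{loday}. Hence,
$$\textstyle{ \HC_r(V) = \bigoplus_{j \geqslant 0}
H^{2j-r}(V,\Omega_V^{\leqslant j}), }$$
where the superscript indicates the naive truncation.

The $p$th power of a local generator of $\mathcal{L}$ is a fiber
coordinate $x$ on $V$. The transition functions between these
coordinates are $p$th powers, so the form $dx/x$ is globally defined.
For $m \geqslant 1$, the $m$th eigensheaf of $\pi_*\Omega_V^i$ is
therefore
$$(\Omega_X^i \otimes \mathcal{M}^m) \;\oplus\;
\tfrac{dx}{x} \wedge (\Omega_X^{i-1} \otimes \mathcal{M}^m),$$
and $d(x^m\alpha) = x^m(d\alpha + m\frac{dx}{x} \wedge \alpha)$. For
$m = 1$, the complex is acyclic, and its truncation in degrees
$\leqslant j$ is quasi-isomorphic to
$(\Omega_X^j \otimes \mathcal{M})[-j]$. So
$$\textstyle{ F_1(z) = \sum_{i,s} \dim
H^s(X,\Omega_X^i \otimes \mathcal{M}) \cdot z^{i-s}. }$$
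For $m = p$, the complex is $K \oplus K[-1]$, where $K$ is the de~Rham
complex of $\mathcal{M}^p$ with its canonical connection. So
$$\frac{F_p(z)}{1+z} = \sum_{j \geqslant 0} \sum_s
\dim H^s(X,K^{\leqslant j}) \cdot z^{2j-s}.$$

We compare $K^{\leqslant j}$ to the canonical truncation
$\tau_{\leqslant j}K$. By the projection formula and the theorem of
Deligne--Illusie~\cite{deligneillusie}, the direct image of the latter
by Frobenius is quasi-isomorphic to
$\bigoplus_{i \leqslant j}(\Omega_X^i \otimes \mathcal{M})[-i]$. It
follows that
$$\frac{F_1(z)}{1-z^2} = \sum_{j \geqslant 0} \sum_s
\dim H^s(X,\tau_{\leqslant j}K) \cdot z^{2j-s}.$$
The two truncations agree for $j \geqslant n$. Hence, the series in the
statement is a Laurent polynomial, and its value at $z = -1$ is
$$\sum_{j=0}^{n-1} \big(\chi(K^{\leqslant j}) -
\chi(\tau_{\leqslant j}K)\big) = \sum_{i=0}^n (-1)^i(n-i)
\big(\chi(\Omega_X^i \otimes \mathcal{M}^p) -
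\chi(\Omega_X^i \otimes \mathcal{M})\big).$$
In terms of the Chern roots $x_1,\dots,x_n$ of $X$, we have
$$\sum_i (-1)^i(1-\epsilon)^i \ch(\Omega_X^i)\td(X) =
\prod_a \Big(x_a + \epsilon\,\frac{x_a}{e^{x_a}-1}\Big).$$
The terms of order zero and one in $\epsilon$ show that
$\sum_i(-1)^i(n-i)\ch(\Omega_X^i)\td(X)$ is the sum of $c_{n-1}(X)$ and
a class of codimension $n$. By the Riemann--Roch theorem, the value in
question is thus $(p-1)\,c_{n-1}(X)\,c_1(\mathcal{M})$.
\end{proof}

\begin{lemma}\label{chern}If $X$ and $Y$ are derived equivalent complex
varieties of dimension $n$, then
$c_1(X)c_{n-1}(X) = c_1(Y)c_{n-1}(Y)$.
\end{lemma}

\begin{proof}The varieties, the kernel, its inverse, and the
isomorphism~\eqref{serre} are defined over a smooth $\Z$-algebra. We
specialize to a geometric point of characteristic $p > n+1$. This does
not change the Chern numbers, and the resulting varieties lift to
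$W_2(\kappa)$. By Lemma~\ref{conjugate}, it suffices to show that the
series $F_m(z)$ for $(X,\omega_X)$ and $(Y,\omega_Y)$ agree. We argue
as for Keller's Calabi--Yau completions~\cite{keller1}.

Let $G$ be a classical generator of $D^b(X)$. Since $\pi$ is affine,
$\pi^*G$ generates the perfect complexes on $V$. Its derived
endomorphism algebra is
$$\textstyle{ R = \bigoplus_{m \geqslant 0} R_m, \hskip10mm
R_m = \RHom(G,G \otimes \omega_X^{pm}). }$$
By~\cite{keller}, we have a natural isomorphism
$\HC_*(V) \simeq \HC_*(R)$, which, in particular, is
$\kappa^*$-equivariant. The composition map
$$\RHom(G,E) \otimes_{R_0}^{\mathbb{L}} R_1 \longrightarrow
\RHom(G,E \otimes \omega_X^p)$$
is a quasi-isomorphism for $E = G$, and hence, for every perfect
complex $E$. It follows that $R$, with its grading by $m$, is
quasi-isomorphic to the tensor algebra over $R_0$ of a cofibrant
replacement of the bimodule $R_1$. If we use the image of $G$ as the
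generator of $D^b(Y)$, then~\eqref{serre} shows that the pairs
$(R_0,R_1)$ for $X$ and $Y$ are quasi-isomorphic. The lemma follows.
\end{proof}

\begin{corollary}\label{betti}Derived equivalent complex fivefolds have
the same Betti numbers.
\end{corollary}

\begin{proof}By~\cite[Theorem~2]{abuaf1} and
Theorem~\ref{abuaftheorem}, the sum $h^{1,1} + h^{2,2}$ and all $h^{p,q}$
with $p \neq q$ are the same for the two varieties. In particular, so
is the Euler characteristic $c_5$. As in~\cite{abuaf1}, where the
canonical bundle is assumed to be trivial, we use the identity of
Libgober--Wood~\cite{libgoberwood},
$$\sum_{p,q}(-1)^{p+q}\big(p - \tfrac{5}{2}\big)^2h^{p,q} =
\tfrac{5}{12}\,c_5 + \tfrac{1}{6}\,c_1c_4.$$
Together with Lemma~\ref{chern}, it shows that $9h^{1,1} + h^{2,2}$ is
the same for the two varieties. So $h^{1,1}$ and $h^{2,2}$ agree as
well.
\end{proof}

\section{The middle degrees}\label{middlesection}

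In this section, we treat the motives whose cohomology lies in the three
middle degrees and prove Theorems~\ref{main} and~\ref{five}.

\begin{proposition}\label{middle}Let $X$ and $Y$ be derived equivalent
varieties of dimension $n$ over $k \subset \C$. Suppose that $B_i(X)$
and $B_i(Y)$ hold for $i \leqslant n-3$ and that $\delta(N) = 0$ for
every indecomposable motive $N$ that has nonzero cohomology in some
degree $\leqslant n-2$. Then $h(X) \simeq h(Y)$.
\end{proposition}

\begin{proof}We first claim that, if $Z = X$ or $Z = Y$, then every
indecomposable summand $N$ of $h(Z)$ of weight $n-1$ admits a positive
morphism $N \to N^*$. By Lemma~\ref{blocks}, $h(Z)$ is the sum of the
polarized motives $L^rP^i$ with $i \leqslant n-3$ and a motive $M$ with
$H^{n-1}(M) = P^{n-1}$. By the Krull--Schmidt theorem, $N$ is isomorphic
to a summand of one of these motives. If it is a summand of some
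$L^rP^i$, then it is polarized. If it is a summand of $M$, then its
cohomology consists of primitive classes, and the algebraic form
$Q(v,Lv')$ is positive on it by~\eqref{hodgeriemann}. This proves the
claim.

Now suppose that $\delta(N) \neq 0$ for some indecomposable $N$. By the
hypothesis and the second relation in~\eqref{relations}, the cohomology
of any such motive lies in the degrees $n-1$, $n$, and $n+1$. By the
first relation, $\delta$ is nonzero on at least two Tate twists of $N$.
A twist shifts degrees by an even integer, so, after replacing $N$ by a
twist, $N$ has weight $n-1$, and the twists in question are exactly $N$
and $N(-1)$. The two relations now give
$$\delta(N^*) = \delta(N(-1)) = -\delta(N) \neq 0.$$
In particular, each of $N$ and $N^*$ is a summand of weight $n-1$ of
$h(X)$ or of $h(Y)$. The claim provides morphisms $N \to N^*$ and
$N^* \to N$ that are bijective on cohomology, so $N \simeq N^*$ by
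Lemma~\ref{cayley}. But then $\delta(N) = -\delta(N)$, a contradiction.
Hence, $\delta$ vanishes identically.
\end{proof}

\begin{lemma}\label{neronseveri}Let $Z$ be a variety of dimension
$n \geqslant 2$ over $k \subset \C$, and let $E$ be the Artin motive
defined by the Galois module $\NS(Z_{\bar{k}}) \otimes \Q$. Then
$h(Z) \simeq E(-1) \oplus M$, where every summand $N$ of $M$ with
$H^2(N) \neq 0$ has $H^{0,2}(N) \neq 0$.
\end{lemma}

\begin{proof}The cycle class map is a morphism $u \colon E(-1) \to h(Z)$.
By the Hodge index theorem, the form $Q(u(v),L^{n-2}u(v'))$ is
non-degenerate. It defines an isomorphism of Artin motives
$E \to E^{\vee}$ that factors through $u$, so $u$ is split injective.
By the Lefschetz theorem on $(1,1)$-classes, the degree two cohomology
of a complement contains no nonzero Hodge class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]The varieties and the
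equivalence are defined over a finitely generated subfield of $k$, so
we may assume that $k \subset \C$. We may also assume that $n = 4$.
Indeed, if we replace $X$ and $Y$ by their products with
$\mathbb{P}^{4-n}$, then $\delta(N)$ is replaced by
$\sum_{j=0}^{4-n}\delta(N(j))$. Since $\delta$ has finite support, these
sums vanish for all $N$ only if $\delta$ does.

We verify the hypotheses of Proposition~\ref{middle}. The statements
$B_0$ and $B_1$ always hold. By Proposition~\ref{lowdegree} and
Lemma~\ref{neronseveri}, it remains to show that $\delta(N(-1)) = 0$
for every indecomposable Artin motive $N$. We apply
Proposition~\ref{signature} to $N$. Let $\mathcal{Z}^j$ be the
$\Q$-vector space of cycles of codimension $j$ on $X_{\bar{k}}$ modulo
homological equivalence. Viewing $N$ as a Galois module, we have
$$A^{2j}(X) = \Hom_{\Gal(\bar{k}/k)}(N,\mathcal{Z}^j).$$
The map $L^4 \colon \mathcal{Z}^0 \to \mathcal{Z}^4$ is bijective. So is
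$L^2 \colon \mathcal{Z}^1 \to \mathcal{Z}^3$, since the preimage of a
Hodge class by $L^2 \colon H^2(X) \to H^6(X)$ is a Hodge class, and
hence, algebraic. The proposition therefore gives
$\delta(N_2) = \delta(N_6)$ and $\delta(N_2) + \delta(N_6) = 0$. Since
$N_2 = N(-1)$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{five}]The last statement follows
from Lemma~\ref{zerocycles}. For the first, we again verify the
hypotheses of Proposition~\ref{middle}.

By Lemma~\ref{neronseveri}, an indecomposable summand $N$ of $h(X)$ or
$h(Y)$ with $H^2(N) \neq 0$ either has $H^{0,2}(N) \neq 0$ or is
isomorphic to $\one(-1)$. In the former case, $\delta(N) = 0$ by
Proposition~\ref{lowdegree}. Hence,
$\delta(\one(-1)) = b_2(X) - b_2(Y)$, which is zero by
Corollary~\ref{betti}. So $\delta$ vanishes on every indecomposable
motive with cohomology in some degree $\leqslant 2$. In particular,
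there is a morphism $f \colon h(X) \to h(Y)$ that is bijective on
$H^2$. The composite
$$H^8(Y) \longrightarrow H^8(X) \longrightarrow H^2(X)
\longrightarrow H^2(Y)$$
of the transpose of $f$, the map given by $B_2(X)$, and $f$ proves
$B_2(Y)$.

By Lemma~\ref{blocks}, $H^3(X)$ is the cohomology of a polarized summand
$h^3(X)$ of $h(X)$. Let $N$ be an indecomposable summand of $h^3(X)$.
Since the inverses of $L^4$ on $H^1(X)$ and of $L^2$ on $H^3(X)$ are
algebraic, Proposition~\ref{signature} applies to $N$. It gives
$\delta(N_3) = \delta(N_7)$ and $\delta(N_3) + \delta(N_7) = 0$, so
$\delta(N) = 0$. It follows that $h^3(X)$ is a summand of $h(Y)$, and
since $b_3(X) = b_3(Y)$, a complement has no cohomology in degree
three. Hence, $\delta$ also vanishes on every indecomposable motive with
cohomology in degree three.
\end{proof}

\section{Chow motives}\label{chowsection}

In this final section, we prove Theorem~\ref{chow}. We work with Chow
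motives over $\C$ with rational coefficients and write $\hh(X)$ for the
Chow motive of $X$. We will use that a homologically trivial
endomorphism of a finite dimensional Chow motive is
nilpotent~\cite[Proposition~7.5]{kimura}. Consequently, two finite
dimensional Chow motives are isomorphic as soon as the associated
homological motives are.

Let $\mathcal{A}$ be the class of summands of finite sums of Tate twists
of motives of curves. These motives are finite dimensional. Let
$\mathcal{T}$ be the class of summands of motives of possibly
disconnected surfaces whose cohomology lies in degree two and contains
no nonzero Hodge class. It is closed under $t \mapsto t^* = t^{\vee}(-2)$.

\begin{lemma}\label{vanishing}Let $t,t' \in \mathcal{T}$. Then
$\Hom(t,t'(j)) = 0$ for $j < 0$, and every morphism $t \to t'$ that
factors through an object of $\mathcal{A}$ is zero.
\end{lemma}

\begin{proof}For every variety $Z$, the motive $\hh(Z) \otimes t$ has no
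cohomology in degrees zero and one and no nonzero Hodge class in degree
two. The projector that defines it therefore annihilates $\CH^0$, the
Picard variety, and the N\'{e}ron--Severi group, so
$\CH^j(\hh(Z) \otimes t) = 0$ for $j \leqslant 1$. This proves the first
statement, since $\Hom(t,t'(j)) = \CH^{2+j}(t^* \otimes t')$. If $Z$ is
a curve, then
$$\Hom(t,\hh(Z)(j)) = \CH^{2+j}(t^* \otimes \hh(Z)), \hskip5mm
\Hom(\hh(Z)(j),t') = \CH^{1-j}(\hh(Z) \otimes t').$$
The first group is zero for $j < 0$ and the second for
$j \geqslant 0$, which proves the second statement.
\end{proof}

The following decomposition is a form of the Chow--K\"{u}nneth
decomposition constructed for these fourfolds by Vial~\cite{vial}.

\begin{lemma}\label{decomposition}If $X$ is a complex fourfold such that
$\CH_0(X)$ is supported on a curve, then $\hh(X) \simeq a \oplus t(-1)$
with $a \in \mathcal{A}$ and $t \in \mathcal{T}$.
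\end{lemma}

\begin{proof}Murre's Picard and Albanese projectors give a decomposition
$$\hh(X) = \one \oplus \hh^1(X) \oplus M \oplus \hh^7(X) \oplus \one(-4)$$
in which $M \simeq M^{\vee}(-4)$, the other summands belong to
$\mathcal{A}$, and $\CH^4(M)$ is the kernel of the Albanese
map~\cite[Section~4]{scholl}. This kernel is zero by Roitman's
theorem~\cite[Theorem~10.11]{voisin}.

By~\cite{blochsrinivas}, a projector on a smooth projective scheme $Z$
of pure dimension $d$ that annihilates $\CH^d(Z)$ is supported on
$D \times Z$ for some divisor $D$. Its image is then a summand of the
motive of a resolution of $D$. So $M$ is a summand of the motive of a
threefold, and hence, so is $M^{\vee}(-3) \simeq M(1)$. Since
$\CH^3(M(1)) = 0$, the same argument shows that $M(1)$ is a summand of
the motive of a surface. By Kahn--Murre--Pedrini~\cite{kmp}, the latter
motive is of the form $a' \oplus t'$ with $a' \in \mathcal{A}$ and
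$t' \in \mathcal{T}$.

By Lemma~\ref{vanishing}, the ideal of $\End(a' \oplus t')$ generated by
the off-diagonal entries has cube zero. Every idempotent is therefore
conjugate to a diagonal one, which shows that $M(1)$ is the sum of a
summand of $a'$ and a summand of $t'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chow}]The Mukai vectors of
$\mathcal{P}$ and of the inverse kernel have components
$\Phi_j \colon \hh(X) \to \hh(Y)(j)$ and
$\Psi_j \colon \hh(Y) \to \hh(X)(j)$. By the
Grothendieck--Riemann--Roch theorem~\cite{orlov1},
$$\textstyle{ \sum_j \Psi_{-j}\Phi_j = \id, \hskip10mm
\sum_j \Phi_{-j}\Psi_j = \id. }$$

In case~(2), this shows that $\hh(Y)$ is a summand of a finite sum of
twists of $\hh(X)$, and hence, is finite dimensional. The statement
then follows from Theorem~\ref{main} or Theorem~\ref{five}.

In case~(1), we write $\hh(X) = a_X \oplus t_X(-1)$ and
$\hh(Y) = a_Y \oplus t_Y(-1)$ as in Lemma~\ref{decomposition} and follow
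Huybrechts' argument for K3 surfaces~\cite{huybrechts1}. We consider the
entry of the first equation that maps $t_X(-1)$ to itself. By
Lemma~\ref{vanishing}, the terms that factor through a twist of $a_Y$
are zero, and so are the terms with $j \neq 0$ that factor through a
twist of $t_Y$. The same applies to the second equation. Hence, $\Phi_0$
and $\Psi_0$ induce mutually inverse isomorphisms between $t_X$ and
$t_Y$. By Theorem~\ref{main} and the Krull--Schmidt theorem, the
homological motives associated with $a_X$ and $a_Y$ are now isomorphic.
Since $a_X$ and $a_Y$ are finite dimensional, we conclude that
$a_X \simeq a_Y$, and hence, that $\hh(X) \simeq \hh(Y)$.
\end{proof}

\end{document}
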